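\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thm2}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rme}{\mathrm e}
\newcommand{\rmi}{\mathrm i}
\newcommand{\rmd}{\mathrm d}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Generic moduli spaces are finite polyhedra]
{Generic moduli spaces of holomorphic curves are finite polyhedra}
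\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for a generic smooth almost complex structure on a closed
symplectic manifold every moduli space of stable maps, with or without
Lagrangian boundary condition, is a finite polyhedron. Multiple covers,
constant components and nodes are included, and there is no assumption on
the dimension, the genus, or the Chern and Maslov classes. Semialgebraic
relations between holomorphic jets cut out unions of open simplices. It
follows that zero-dimensional moduli spaces of somewhere injective curves
are finite, and that each moduli space bifurcates only finitely often along
a generic path.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

Transversality theory describes the holomorphic curves that have an
injective point. For a generic almost complex structure they form
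manifolds. By a theorem of Zehmisch \cite{zehm} this remains true if one
imposes relations between finitely many derivatives at interior and boundary
points. The theory says little about the ends of these manifolds, or about
the part of the Gromov compactification where curves are multiply covered or
have constant components. In general it does not even tell whether a moduli
space of dimension zero is finite. We will show that generically the whole
compactification has finite topology.

Let $(M,\omega)$ be a closed symplectic manifold and $L$ a closed Lagrangian
submanifold, which may be empty. A {\bf type} $\mathbf g$ consists of a
genus and of numbers of boundary components, interior marked points and
boundary marked points. For a compatible almost complex structure $J$ and
$A\in H_2(M,L)$ let $\Mbar_{\mathbf g}(A,J)$ be the space of stable
$J$-holomorphic maps of type $\mathbf g$ and class $A$ with boundary on $L$.
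For a smooth family $(J_s)_{s\in\R^d}$ put
\[
\Mbar=\big\{(s,u)\;\big|\;s\in[0,1]^d,\ u\in\Mbar_{\mathbf g}(A,J_s)\big\}.
\]
This is a compact Hausdorff space, see \cite{grom,liu,mcsa}. The case $d=0$
is that of a single $J$.

We fix a real analytic structure for which $\omega$ and $L$ are analytic
(Lemma \ref{anstr}) and an analytic embedding $M\subset\R^{\nu}$. The almost
complex structures are only smooth. By a {\bf jet relation} we mean a
semialgebraic set $R$ of tuples of Taylor polynomials with values in
$\R^{\nu}$, one for each marked point. A map satisfies $R$ if its jets lie
in $R$ for some choice of conformal coordinates at the marked points. Point
constraints, multiple points, singularities and self-tangencies are
examples.

\begin{thm2}
For every $d\geq0$ there is a comeagre set of smooth families
$(J_s)_{s\in\R^d}$ of compatible almost complex structures such that the
following holds for all $\mathbf g$ and $A$.
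\begin{enumerate}
\item The space $\Mbar$ is homeomorphic to a finite simplicial complex.
\item The cube $[0,1]^d$ is a disjoint union of finitely many cells, over
each of which $\Mbar$ is a topologically trivial bundle.
\item The triangulation and the trivializations can be chosen to respect the
topological type of the domain, the set of somewhere injective curves with
smooth domain, and any finite collection of jet relations.
\end{enumerate}
\end{thm2}

In particular, for generic $J$ {\it every zero-dimensional moduli space of
somewhere injective curves subject to a jet relation is finite}. In any
dimension the set of its Gromov limits has smaller dimension than the space
itself. These and other consequences are collected in Section \ref{conseq}.

Finiteness was known where degenerations can be excluded. This applies to
spheres in semipositive manifolds \cite[Chapter 6]{mcsa} and, under similar
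hypotheses, to genus one by work of Zinger \cite{zing}. For Calabi--Yau
threefolds it follows from Wendl's super-rigidity theorem \cite{wend}, after
partial results of Eftekhary \cite{efte}. Doan and Walpuski \cite{dowa}
treat curves through constraints in six-manifolds. In general, covers of
spheres with negative Chern number and of discs with negative Maslov number
defeat the dimension count. To our knowledge neither finiteness nor
triangulability was known for generic smooth $J$ in this generality. We do
not exclude any degeneration, and we obtain no effective bounds.

The proof has two independent parts. In Section \ref{necks} we show that
Kuranishi maps have complete expansions in $T^j\rme^{-kT}$, where $T$ is the
length of a neck. If $J$ is analytic, they also extend holomorphically to a
large domain of complex lengths. For the earlier exponential decay estimates
see \cite{fooo,lish}. In Section \ref{tame} we show that functions with
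these properties generate an o-minimal structure when the parameter, here
$J$, is generic. The difficulty is that multiple covers force identities
between Kuranishi maps which no perturbation removes. We do not try to list
them. Instead we show that an identity which holds formally at a generic
parameter holds formally at all nearby parameters. It then holds exactly at
the analytic ones, and by continuity at all of them. Section \ref{adm} sets
up the class of functions, and Section \ref{moduli} combines the two parts.

Section \ref{tame} builds on several known ideas. Grigoriev \cite{grig} and
Le Gal \cite{lega} proved o-minimality for generic smooth functions on a
cube and on an interval, where the jets can be varied freely. The use of the
Phragm\'en--Lindel\"of principle for power-logarithmic expansions is due to
Ilyashenko \cite{ilya} and was developed in \cite{krs,spei}. The passage
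from quasianalyticity to o-minimality by monomialization follows
\cite{rsw,rose}. Our frames are a variant of the transbases in \cite{hoev}.
Flags of scales and nested complex domains also underlie the recent uniform
bound for limit cycles of polynomial vector fields \cite{open}, from which
Gulkanov \cite{gulk} derives a bound for generic smooth families. We use no
result of these papers. Besides standard facts on holomorphic curves and on
o-minimal sets, our main external input is a theorem of Lion \cite{lion}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Admissible functions\label{adm}}

\subsection{Definition}

Let $\PP$ be a separable Fr\'echet space and $\PP^{\mathrm{an}}$ a dense
linear subspace, whose elements we call {\bf analytic}. A {\bf slice} is a
finite-dimensional linear subspace of $\PP^{\mathrm{an}}$. Put
\[
P_N(X)=\prod_{0\leq k<N}(X+k)^{4k+1}.
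\]

\begin{defi}
Let $U\subset\PP$ and $V\subset\R^n$ be open. A real function $F(p,x,T)$ on
$U\times V\times(T_0,\infty)^m$ is {\bf admissible} if:
\begin{itemize}
\item[(A1)] It is smooth in $(x,T)$. Its derivatives of all orders $\geq 0$
are continuous in $(p,x,T)$ and bounded on $K\times[T_1,\infty)^m$ for
compact $K\subset U\times V$ and $T_1>T_0$.
\item[(A2)] For every slice $W$, every $(p,x)\in(U\cap W)\times V$ and every
$T_1>T_0$ there is $\varepsilon>0$ such that $F$ has a bounded holomorphic
extension to the product of the complex $\varepsilon$-ball about $(p,x)$ in
$(W\times\R^n)\otimes\mathbb C$ with
\[
\big\{\re T>T_1,\ |\im T|<\varepsilon(\re T)^2\big\}^m.
\]
\item[(A3)] On the sets in (A1) and (A2),
$P_N(\partial_{T_i})F=O(\rme^{-\mu\re T_i})$ for all $i$, $N$ and $\mu<N$.
\end{itemize}
\end{defi}

\begin{lem}\label{coeff}
The derivatives of an admissible function $F$ are admissible. For each $i$
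there are admissible functions $F_{kj}$ of the variables other than $T_i$
such that
\begin{equation}\label{expF}
F-\sum_{k<N}\sum_{j\leq4k}T_i^j\rme^{-kT_i}F_{kj}
\end{equation}
and all its derivatives are $O(\rme^{-\mu\re T_i})$ for all $N$ and $\mu<N$.
The same $\varepsilon$ serves in {\rm(A2)} for all derivatives and iterated
coefficients.

Conversely, {\rm(A3)} follows from {\rm(A1)} and {\rm(A2)} if there are
bounded $F_{kj}$ for which \eqref{expF} is $O(\rme^{-(N-1)\re T_i/3})$ for
all $N$.
\end{lem}

\begin{proof}
An exponential estimate for a function with bounded derivatives passes to
the derivatives, with an arbitrarily small loss in the exponent. On the real
sets this is the Landau--Kolmogorov inequality. On the complex sets it is
Cauchy's estimate, which costs an arbitrarily small change of $\varepsilon$
and $T_1$. This proves the first and the last assertion.

Write $T=T_i$ and $Q=P_N(\partial_T)F$. Let $k_N$ solve
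$P_N(\partial)k_N=0$ with Cauchy data $(0,\ldots,0,1)$. The function
\[
-\int_0^{\infty}k_N(-\sigma)\,Q(T+\sigma)\,\rmd\sigma
\]
is $O(\rme^{-\mu\re T})$ with all derivatives. It differs from $F$ by an
element of the kernel of $P_N(\partial_T)$, and this defines the $F_{kj}$,
independently of $N>k$. Each $F_{kj}$ is a linear combination of derivatives
of $F$ at a fixed real $T_2$ and of integrals
$\int_0^{\infty}\sigma^a\rme^{k\sigma}Q(T_2+\sigma)\,\rmd\sigma$. Hence it
satisfies (A1) and (A2).

Let $T'$ be another length and $\mu'<N'$. Then $P_{N'}(\partial_{T'})Q$ is
both $O(\rme^{-\mu\sigma})$ and $O(\rme^{-\mu'\re T'})$. It is therefore
$O(\rme^{-\theta\mu\sigma-(1-\theta)\mu'\re T'})$ for $0<\theta<1$. Taking
$\theta$ small, and then $N$ and $\mu$ so large that $\theta\mu>k$, gives
(A3) for $F_{kj}$.
\end{proof}

\subsection{Tameness}

Given a collection of functions, a subset of $\R^n$ is {\bf definable} if it
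arises from their graphs and from semialgebraic sets by products, Boolean
operations and projections. The collection generates an {\bf o-minimal
structure} if every definable subset of $\R$ is a finite union of points and
intervals, see \cite{dries}.

\begin{thm}\label{omin}
Let countably many admissible functions be given. For all $p_0$ in a
comeagre subset of $\PP$, the restrictions of the functions
$F(p_0,\,\cdot\,)$ to the sets $K\times[T_1,\infty)^m$ generate an o-minimal
structure. Here $F$ runs over the given functions with $p_0\in U$, $K$ over
the compact boxes in $V$, and $T_1>T_0$.
\end{thm}

The proof is given in Section \ref{tame}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Long necks\label{necks}}

\subsection{Almost complex structures}

For $L=\emptyset$ the next lemma is in \cite{kulo}.

\begin{lem}\label{anstr}
There is a real analytic structure on $M$ for which $\omega$ and $L$ are
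analytic.
\end{lem}

\begin{proof}
Start with a structure for which $L$ is analytic. Hodge theory for an
analytic metric writes $\omega$ as an analytic form plus $\rmd\beta_0$.
Since $\rmd\beta_0|_{TL}$ is analytic, Hodge theory on $L$ writes
$\beta_0|_{TL}$ as an analytic form plus an exact one. Extending both to $M$
we get $\omega=\omega_1+\rmd\beta$ with $\omega_1$ analytic and
$\beta|_{TL}=0$. By Cartan's Theorem A, $\beta$ is a combination with smooth
coefficients of analytic forms that vanish on $TL$. Approximating the
coefficients gives an analytic $\beta'$ near $\beta$ with $\beta'|_{TL}=0$.
The Moser isotopy from $\omega$ to $\omega_1+\rmd\beta'$ preserves $L$. Pull
back the analytic structure.
\end{proof}

Fix an analytic compatible $J_0$. Let $\PP$ be the space of smooth families
$p(s)$, $s\in\R^d$, of endomorphism fields that anti-commute with $J_0$ and
are symmetric for $\omega(\,\cdot\,,J_0\,\cdot\,)$. The formula
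$J_{p,s}=J_0\exp p(s)$ identifies $\PP$ with the space of families of
compatible structures. We let $\PP^{\mathrm{an}}$ be the dense subspace of
families that are analytic on $\R^d\times M$.

\subsection{Plumbing}

Let $\Sigma_*$ be a nodal Riemann surface with boundary and marked points. A
{\bf plumbing family} $\CC\to B$ is obtained as follows. Deform the
normalization, its special points, and conformal coordinates at the nodes
analytically in a parameter $\sigma$. Then replace the $i$-th node by a
{\bf neck} $[0,T_i]\times Y$, where $T_i=\infty$ means that the node is
kept. At an interior node $Y=\R/2\pi\Z$, there is a twist angle
$\vartheta_i$, and $t_i=\rme^{-T_i+\rmi\vartheta_i}$. At a boundary node
$Y=[0,\pi]$ and $t_i=\rme^{-T_i}$. A boundary circle that is collapsed to a
point is treated in the analysis as an interior node without twist, at which
a constant disc is attached. Here $t_i=\rme^{-2T_i}$. The coordinates on $B$
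are $b=(\sigma,t)$.

We extend a map $u_*$ on $\Sigma_*=\CC_0$ continuously to $\CC$ near
$\CC_0$, and call a map on $\CC_b$ {\bf $\varepsilon$-close} to $u_*$ if its
$C^0$-distance from the extension is less than $\varepsilon$. Evaluation at
the marked points is denoted by $\ev$.

\subsection{Local models}

\begin{prop}\label{local}
Let $u_*$ be a $J_{p_*,s_*}$-holomorphic map on $\Sigma_*$ with boundary on
$L$. Assume that no non-zero element in the kernel of the linearized
Cauchy--Riemann operator vanishes at all marked points. For every small
$\varepsilon>0$ there are neighbourhoods $U$ of $p_*$ and $O$ of
$(s_*,0,\ev u_*)$ with the following properties.
\begin{enumerate}
\item For $p\in U$ and $(s,b,y)\in O$ there is at most one
$J_{p,s}$-holomorphic map $u$ on $\CC_b$ with boundary on $L$ that is
$\varepsilon$-close to $u_*$ and has $\ev u=y$.
\item The set $Z\subset U\times O$ where $u$ exists is closed, and $u$
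depends continuously on the point of $Z$.
\item Fix the set of nodes with $t_i=0$, and confine the twist angles to one
of finitely many boxes. Then $Z$ is given by equations $e(p,x,T)=0$ and
$y=y(p,x,T)$ with admissible components. Here $x$ consists of $s$, $\sigma$,
the twist angles and linear functions of $y$.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf Step 1: The equation.}
We call the complement of the necks the thick part. Trivialize the family of
thick parts, keeping the marked points fixed and absorbing small changes of
the twist angles. Its complex structure then depends analytically on
$\sigma$ and on the angles.

Near the image of a node choose analytic coordinates in which
$J_{p_*,s_*}(0)$ is the standard matrix $I$, and in which $L=\R^n$ if the
node is on the boundary. For $q$ near $0$, with $q\in\R^n$ in the boundary
case, let $\Phi$ be the linear map that fixes $\R^n$ and satisfies
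$\Phi I=J_{p,s}(q)\Phi$. On the neck we write $u=q+\Phi v$. In coordinates
$(\tau,\theta)$ the Cauchy--Riemann equation becomes
\begin{equation}\label{cr}
v_{\tau}+\mathsf Av+Q(v)v_{\theta}=0,\qquad
\mathsf A=I\partial_{\theta},\qquad Q(0)=0,
\end{equation}
where $Q$ also depends on $(p,s,q)$. In both cases $\mathsf A$ is
self-adjoint with spectrum $\Z$. The matrix $I$ is real and is unrelated to
the complexification below.

Over the thick part we represent $u$ by a section $v$ of $u_*^*TM$. We use
analytic local parametrizations of $M$ that depend smoothly on the point of
the surface and map $TL$ to $L$ along the boundary. They are constructed,
and matched with $q+\Phi v$ on the collars, by convex interpolation in
analytic charts that flatten $L$. We project $\bar\partial_Ju$ to a fixed
bundle of $(0,1)$-forms, so that it is given by \eqref{cr} on the necks.

Let $\delta$ be the distance to the thick part and $\rho=\rme^{\delta/4}$.
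We use the $\rho$-weighted $H^3$-norm for $v$ and the $\rho$-weighted
$H^2$-norm for the equation. On a finite neck we determine $q$ by requiring
that $v$ has no component in $\ker\mathsf A$ at the midpoint. When all $T_i$
are infinite, the linearization at $u_*$ in $(q,v)$ is the usual Fredholm
operator of the nodal curve. Choose a complement $E$ of its image,
consisting of smooth forms supported away from the nodes. Shortening the
necks by a constant, we assume that they are supported in the thick part. By
hypothesis there is a linear map $\pi$ such that $\pi\circ\ev$ is an
isomorphism on the kernel. Then
\[
\FF(q,v,e)=\big(\bar\partial_Ju-e,\ \pi(\ev u)-\eta\big),\qquad e\in E,
\]
has an invertible linearization at $u_*$. We include $\eta$ in $x$.

{\bf Step 2: Uniform estimates.}
We give a meaning to complex lengths $T=T^{\circ}+\lambda$, where
$T^{\circ}$ is real, $|\re\lambda|<1/2$ and
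$|\im\lambda|\leq(T^{\circ})^2$. Fix a smooth $\chi$ with support in
$(-1,1)$, $0\leq\chi\leq1$ and $\int\chi=1$. On the neck of length
$T^{\circ}$ define $\gamma$ by $\gamma(0)=0$ and
$\gamma'=1+\lambda\chi(\tau-T^{\circ}/2)$, and replace \eqref{cr} by
\[
v_{\tau}+\gamma'\big(\mathsf Av+Q(v)v_{\theta}\big)=0.
\]
Let $\|v\|_{\lambda}$ be the $H^3$-norm on the thick part with unit collars,
plus the weighted $H^2$-norm of $v_{\tau}+\gamma'\mathsf Av$ on the necks.
This norm bounds the weighted $H^3$-norm. The constant is independent of $T$
outside the middle region $|\tau-T^{\circ}/2|<2$, and is polynomial in
$T^{\circ}$ inside it.

To see this, cut $v$ off in the collars and expand it in eigenfunctions of
$\mathsf A$. As $\re\gamma'\geq1/2$, the Green function for an eigenvalue
$j\neq0$ is bounded by $\rme^{-|j||\tau-\tau'|/2}$, which beats the weight.
For the eigenvalue $0$ integrate from the midpoint. Young's inequality now
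bounds $\rho v$ and $\rho\mathsf Av$ in $L^2$. Outside the middle region
apply local elliptic estimates. Inside it apply the same argument to
$\tau$-derivatives of a cut-off of $v$, and recover the remaining
derivatives from the equation.

The nonlinear term vanishes to second order in $v$. In the middle region the
extra factor $\rho^{-1}=O(\rme^{-T^{\circ}/8})$ absorbs all polynomial
losses. So the derivatives of $\FF$ in $(x,q,v,e)$ are bounded on a fixed
ball, uniformly in the lengths. Finitely many of the bounds are uniform for
$p$ near $p_*$, and all are uniform for $p$ in compact sets.

Cut off the section representing $u_*$ at $\delta=T_i^{\circ}/4$ on each
finite neck. This gives an approximate solution, whose error tends to zero
as the lengths tend to infinity. We claim that the linearization $D$ at this
point has a uniformly bounded inverse if all $T_i^{\circ}$ are large or
infinite. Far inside the necks, $D$ acts on $\dot v$ as
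$\partial_{\tau}+\gamma'\mathsf A$ up to an operator of small norm. Hence
\[
\|\dot v\|_{\lambda}\leq
C\big(\|D(\dot q,\dot v,\dot e)\|+|\dot q|+|\dot e|+\|\dot v\|_{L^2(K)}\big)
\]
for a fixed compact set $K$. A sequence of unit vectors whose images tend to
zero, with lengths tending to infinity, would thus subconverge to a non-zero
element in the kernel for the nodal curve. There is none. The index is zero
for $\lambda=0$ by additivity, and for all $\lambda$ by continuity. This
proves the claim.

{\bf Step 3: Real solutions.}
Let $\lambda=0$. By the inverse function theorem, $\FF$ is uniformly
bi-Lipschitz on a fixed small ball. It has exactly one zero there for
$(p,x)$ near the base point and $T_i\in(T_0,\infty]$. Put $F=(e,\ev u)$.

Holomorphic cylinders and strips with small image decay exponentially at any
rate less than $1$, see \cite[Section 4.7]{mcsa} and \cite{frau}. Thus
$v=O(\rme^{-\delta/2})$ with all derivatives. Together with elliptic
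estimates on the thick part, this also shows that a solution lies in our
ball whenever $e$ is small and $u$ is sufficiently $C^0$-close to $u_*$.
This gives (1). Shrink the neighbourhoods until all our solutions are
$\varepsilon/2$-close to $u_*$. They are equicontinuous on $\CC$, so
uniqueness gives (2). Moreover, $Z$ is the set where $F=(0,y)$ for
$\eta=\pi(y)$.

It remains to show that $F$ is admissible in the finite lengths. A real
$\lambda$ merely reparametrizes the neck of length $T^{\circ}+\lambda$.
Hence $T$ is a parameter of the same kind as $x$, and (A1) follows from the
uniform bounds.

{\bf Step 4: Complex solutions.}
Let $p$ lie in a slice. Then $\FF$ extends holomorphically, with uniform
bounds, to a complex neighbourhood of the real ball whose width does not
depend on the lengths. Let $|\im\lambda_i|<\varepsilon'(T_i^{\circ})^2$. The
real solution for $\re\lambda$ solves the equation for $\lambda$ up to an
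error
\[
O\Big(\varepsilon'\sum_i(T_i^{\circ})^2\,
\rme^{T_i^{\circ}/8-T_i^{\circ}/2}\Big)=O(\varepsilon'),
\]
and its norm changes by $O(\varepsilon')$. For small $\varepsilon'$, Step 2
yields a unique solution nearby. It depends holomorphically on $\lambda$, on
$x$ and on the point of the slice. The extensions of $F$ obtained from
different $T^{\circ}$ agree for real arguments. Their domains are convex and
invariant under conjugation, so they patch. This proves (A2).

{\bf Step 5: A formal solution.}
Consider one neck, of length $T$. The other variables are real, or complex
as in Step 4, and all estimates will be uniform in them. Let $(U_0,e_0)$ be
the solution for $T=\infty$. On the two ends we write maps as $q+\Phi v$,
where $q$ is now frozen at the value of this solution at the node. We use
$\tau$ on the left end and $\tau'=T-\tau$ on the right end.

Expansion in eigenfunctions shows the following. Suppose that $v$ grows at
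most exponentially on an end. Suppose also that $v_{\tau}+\mathsf Av$ is, up
to $O(\rme^{-\mu\tau})$ with $\mu\notin\Z$, a finite sum of terms
$\rme^{a\tau}f_a$ with $a\in\Z$ and $f_a$ polynomial in $\tau$. Then the
same is true of $v$, and the degrees rise by at most one. Since $Q(0)=0$,
iteration shows that $U_0$ has such expansions to all orders. So does any
exponentially bounded solution of the equation linearized at $U_0$, provided
the right-hand side has them.

We construct $(U_k,e_k)$ for $k\geq1$, polynomial in $T$ of degree less than
$4k$, such that $\sum_k\rme^{-kT}(U_k,e_k)$ solves $\FF=0$ formally on the
surface with two infinite ends, and
\[
U_k\sim\sum_{a\geq0}v_{ak}\,\rme^{(k-a)\tau}\quad\text{on the left},\qquad
U_k\sim\sum_{b\geq0}v_{kb}\,\rme^{(k-b)\tau'}\quad\text{on the right}.
\]
Here $v_{00}=0$, and $v_{ab}(\tau,T,\theta)$ is the same on both sides and
is a polynomial in $(\tau,T)$ of degree less than $2(a+b)$. Inserting
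$\sum v_{ab}\rme^{-a\tau-b\tau'}$ into \eqref{cr} gives equations
\begin{equation}\label{formal}
(\partial_{\tau}+\mathsf A+b-a)\,v_{ab}=R_{ab},
\end{equation}
where $R_{ab}$ is a sum of products of at least two coefficients whose
indices add up to $(a,b)$.

Suppose that $U_j$ is known for $j<k$. Then $v_{ab}$ is known and satisfies
\eqref{formal} whenever $\min(a,b)<k$. Choose a solution $\bar v$ of
\eqref{formal} for $(a,b)=(k,k)$ of degree less than $4k$. The equation for
$(U_k,e_k)$ is the linearized one with a known right-hand side. Subtract
from $U_k$ cut-offs of
\[
\bar v+\sum_{a<k}v_{ak}\,\rme^{(k-a)\tau}\qquad\text{and}\qquad
\bar v+\sum_{b<k}v_{kb}\,\rme^{(k-b)\tau'}
\]
on the two ends. By \eqref{formal} the remaining right-hand side is
$O(\rme^{-\delta/2})$ there. Apply the inverse of the linearization for
$T=\infty$ to the coefficient of each power of $T$. The result has the same
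limit $c$ on both ends, and we put $v_{kk}=\bar v+c$. The further terms of
$U_k$ define $v_{ak}$ and $v_{kb}$ for $a,b>k$. They satisfy \eqref{formal}.
The degree bound persists, because $\deg R_{ab}\leq2(a+b)-2$ and polynomial
solutions of the homogeneous equation do not depend on $\tau$.

{\bf Step 6: The expansion.}
Away from the middle of the neck use $\sum_{k\leq N}\rme^{-kT}(U_k,e_k)$. In
the middle use
\[
\sum_{a,b\leq N}v_{ab}(\gamma,T,\theta)\,\rme^{-a\gamma-b(T-\gamma)},
\]
and interpolate over two unit intervals. The error in the equation and the
mismatch are $O(|T|^C\rme^{-(N+1)T^{\circ}/2})$. Therefore $\FF$ is
$O(\rme^{-NT^{\circ}/3})$ at this map. Its distance from the cut-off of
$U_0$ tends to zero, so for large $T^{\circ}$ it lies in the ball on which
$\FF$ is bi-Lipschitz. Hence it differs from the true solution by
$O(\rme^{-NT^{\circ}/3})$. The last part of Lemma \ref{coeff} gives (A3).
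\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Generic tameness\label{tame}}

In this section we prove Theorem \ref{omin}. By Lemma \ref{coeff} we may
assume that the given family is closed under derivatives and under taking
coefficients.

\subsection{Moving the real numbers}

There is a countable family $\BB$ of functions $f(p,a)$, each defined on the
product of an open set $U\subset\PP$ and an open box, with the following
properties. Its germs include those of the given functions, of $\exp$, and
of the polynomials over $\mathbb Q$. They are closed under derivatives,
composition and implicit functions in the variables $a$. Every $f\in\BB$ is
smooth in $a$ with continuous derivatives, and is analytic when $p$ is
confined to a slice.

For $f\in\BB$ and a compact rational box $K$, the set of $p$ for which
$f(p,\,\cdot\,)$ has zero Taylor series at some point of $K$ is closed in
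$U$. We call $p_0$ {\bf generic} if it lies in the boundary of none of these
sets. This is a comeagre condition, as in Fort's theorem \cite{fort}. From
now on $p_0$ is generic.

Suppose that $f(p_0,\,\cdot\,)$ has zero Taylor series somewhere. Then the
same is true for all $p$ near $p_0$. For analytic $p$ it follows that
$f(p,\,\cdot\,)=0$. By continuity, $f$ vanishes identically for $p$ near
$p_0$.

\begin{lem}\label{lift}
To every $a\in\R$ one can assign a germ $\tilde a(p)$ at $p_0$, continuous
and analytic on slices, with $\tilde a(p_0)=a$, such that for all $f\in\BB$
\[
c=f(p_0,a_1,\ldots,a_n)\quad\Longrightarrow\quad
\tilde c(p)=f\big(p,\tilde a_1(p),\ldots,\tilde a_n(p)\big).
\]
\end{lem}

\begin{proof}
Call $S\subset\R$ independent if, for every tuple $b$ of distinct elements
of $S$, each germ of $\BB$ at $(p_0,b)$ with value zero is the zero germ.
The empty set is independent by the preceding remark. Choose a maximal
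independent set $S$. We claim that every $a\in\R$ has the form
$\varphi(p_0,b)$ with $\varphi\in\BB$ and $b$ from $S$.

If $a\notin S$, there is a non-zero germ $f$ with $f(p_0,b,a)=0$. Choose it
with $b$ as short as possible. Its Taylor series in $(b,a)$ is non-zero.
Passing to a derivative, we may assume that its gradient is non-zero. If
$\partial_af\neq0$ we solve for $a$. Otherwise we solve, say, for
$b_1=\psi(p,b',a)$, and $\partial_a\psi$ vanishes at our point. By
minimality $\partial_a\psi$ is the zero germ, so we may replace $a$ in
$\psi$ by a nearby rational number. Then $b_1-\psi$ contradicts
independence. This proves the claim.

Put $\tilde a(p)=\varphi(p,b)$. By independence this is well defined and
compatible with $\BB$.
\end{proof}

We call $\tilde a$ the {\bf lift} of $a$. Lifting is a ring homomorphism.
{\it Whenever a formula below is evaluated at $p\neq p_0$, all real
constants and exponents in it are replaced by their lifts.} Neighbourhoods
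$U$ of $p_0$ are convex. A continuous function on $U$ that is analytic on
slices and vanishes near $p_0$ then vanishes on $U$.

\subsection{Frames and terms}

A {\bf frame} consists of {\bf scales} $\ell_1,\ldots,\ell_r$ and of
variables $w_1,\ldots,w_n$ with {\bf heights}
$0\leq h_1\leq\ldots\leq h_n\leq r$. Each scale is {\bf free} or
{\bf bound}, and $\ell_1$ is free. The free scales and the $w_j$ are
coordinates. The bound scales are functions of these and of $p$, specified
below. We put $\ell_0=1$ and $\mm^{\lambda}=\rme^{-\lambda\cdot\ell}$.
Vectors $\lambda$ are ordered by the sign of the last non-zero entry.

A {\bf grid} is a set $\lambda_0+\N\mu_1+\ldots+\N\mu_s$ with all $\mu_i>0$.
A {\bf series} is a formal sum $\sum c_{\lambda\beta}\mm^{\lambda}w^{\beta}$
with $\lambda$ in a grid. It is {\bf bounded} if only $\lambda\geq0$ occur,
and {\bf small} if in addition the constant term is zero. It is {\bf normal}
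if it equals $\mm^{\lambda}(c+\text{small})$ with $c\neq0$. By Dickson's
lemma the exponents of a bounded series lie in a grid with $\lambda_0=0$.
Hence small series can be substituted for the $w_j$.

The following definitions and the next three statements are made by a
simultaneous induction on $k$. The domain $D_k(U,C)$ consists of the $p\in
U$, the $w$ and the free scales up to $\ell_k$ with
\[
\max|w_j|<1/C,\qquad\ell_j>C\ell_{j-1}\quad(1\leq j\leq k).
\]
We always take $U$ small and $C$ large. For analytic $p$ consider the
complex coordinates that satisfy
\[
\max|w_j|<1/C,\qquad\re\ell_j>C\re\ell_{j-1},\qquad
|\im\ell_j|<(\re\ell_j)^2/C\quad(1\leq j\leq k).
\]
The {\bf complex domain} is the component of this set that contains the
points of $D_k(U,4C)$ over $p$, see Lemma \ref{conn}.

A {\bf term of level $k$} is a function $G$ on some $D_k(U,C)$. If $k\geq1$
it comes with an expansion $\sum_{\lambda}G_{\lambda}\rme^{-\lambda\ell_k}$
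whose coefficients are terms of level $k-1$. Expanding repeatedly, and
finally taking Taylor series at $w=0$, we get a sum
$\sum c_{\lambda\beta}(p)\mm^{\lambda}w^{\beta}$. We require:
\begin{itemize}
\item[(T1)] The same $U$ and $C$ serve for $G$ and all its iterated
coefficients. These functions and their $w$-derivatives of all orders are
continuous. For analytic $p$ they are real analytic, and they extend
holomorphically to the complex domains with a common constant $C(p)\geq C$.
\item[(T2)] For all $N$ and $\beta$, every sufficiently long partial sum $S$
satisfies
\[
|\partial_w^{\beta}(G-S)|\leq\exp\big(-N\re\ell_k+C'\re\ell_{k-1}\big)
\]
for some $C'$. This holds on the real domain, uniformly for $p$ in compact
sets, and on each complex domain. For $k=0$ the $\partial^{\beta}_wG$ are
bounded in the same sense.
\item[(T3)] The exponents lie in a grid, and the entries of its generators
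have lifts that are defined and keep their signs on $U$. Each
$c_{\lambda\beta}$ is analytic on slices and is the lift of its value at
$p_0$.
\end{itemize}
The series of $G$ is
$\hat G=\sum c_{\lambda\beta}(p_0)\mm^{\lambda}w^{\beta}$. We call $G$
bounded, small or normal if $\hat G$ is. A term {\bf involves} only certain
variables if it and its coefficients are independent of the others. A term
of level $k$ is also one of each higher level.

Finally, a bound scale $\ell_k$ is a normal term
$\mm^{-\alpha_k}(c+\text{small})$ of level $k-1$ with $c>0$ and
$\alpha_k>0$, which involves only variables of height less than $k$. The
$\alpha_k$ are required to increase strictly with $k$.

\begin{lem}\label{conn}
Any two points of $D_k(U,4C)$ over the same $p$ are joined by a path in
$D_k(U,C)$ over $p$.
\end{lem}

\begin{proof}
Use $\ell_1$, $w$ and the ratios $\kappa_j=\ell_j/\ell_{j-1}$ for free
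$j>1$ as coordinates. By Lemma \ref{est} at lower levels, a bound scale
$\ell_i$ is within a factor $2$ of $c\,\mm^{-\alpha_i}$. Hence
$\ell_i\geq\rme^{\varepsilon\ell_1}\ell_{i'}$, where $i'$ is the preceding
bound index, or $1$ if there is none. So $\ell_i>C\ell_{i-1}$ is automatic
if the ratios between $i'$ and $i$ are at most $\ell_1$. In particular the
convex set given by $\ell_1>C$, $C<\kappa_j\leq\ell_1$ and $\max|w_j|<1/C$
lies in the domain.

Start at a point of $D_k(U,4C)$. Lower the $\kappa_j$ to
$\min(\kappa_j,\ell_1)$ one at a time, in descending order of $j$. While
$\kappa_j$ moves, only the inequality for the first bound index $i>j$ needs
to be checked. If $\alpha_i$ involves a scale of index at least $j$, then
$\ell_i\geq\rme^{\varepsilon\ell_j}>C\ell_j^r\geq C\ell_{i-1}$. Otherwise
$\mm^{-\alpha_i}$ has not changed since the start. Then $\ell_i$ has dropped
at most by a factor $4$, and $\ell_{i-1}$ has not increased.
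\end{proof}

\subsection{Quasianalyticity}

\begin{prop}\label{qa}
A term on $D_k(U,C)$ with $\hat G=0$ vanishes on $D_k(U,4C)$ and on its
complex domains.
\end{prop}

\begin{proof}
By (T3) all $c_{\lambda\beta}$ vanish on $U$. By continuity it suffices to
treat analytic $p$. By Lemma \ref{conn} it then suffices to show that $G$
vanishes on a non-empty open subset of the fibre of $D_k(U,4C(p))$ over $p$.
For $k=0$ this is clear. For $k\geq1$ the coefficients vanish by induction,
so for every $N$
\begin{equation}\label{flat}
|G|\leq\exp\big(-N\re\ell_k+C'\re\ell_{k-1}\big)
\end{equation}
on the complex domain. By the Phragm\'en--Lindel\"of principle, a bounded
holomorphic function on a right half-plane vanishes if it is $O(\rme^{-Nz})$
on the real axis for all $N$. If $\ell_k$ is free, fix the other coordinates
and apply this with $\ell_k=z+z^{3/4}$ for large $\re z$. From now on
$\ell_k$ is bound.

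{\bf Step 1: Reduction to one variable.}
Fix a small real $w$ and real ratios $\kappa_j>4C(p)$. Put $g_0=\ell_1$, and
let $g_1,\ldots,g_m=\ell_k$ be the bound scales. They are functions of
$g_0$, and each scale is a constant multiple of some $g_i$. For $i\geq1$,
\[
g_i=u_i\exp a_i(g_0,\ldots,g_{i-1}),
\]
where $a_i$ is a linear form and $u_i$ is close to a positive constant. The
last non-zero coefficients of $a_i$ and of $a_i-a_{i-1}$ are positive. Let
$j(i)$ be the index of the last variable in $a_i$. It is non-decreasing in
$i$.

Put $g_{-1}=1$. Let $E_i(B)$ be the component, containing the large real
numbers, of the set of complex $g_0$ with
\begin{equation}\label{region}
\re g_j>B\re g_{j-1},\qquad|\im g_j|<(\re g_j)^2/B\qquad(0\leq j\leq i).
\end{equation}
For large $B$ it lies in the complex domain. We claim that, for large $B$
and as $\re g_0\to\infty$ in $E_i(B)$, the derivatives with respect to $g_0$
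satisfy
\begin{equation}\label{deriv}
g_i'=c_i\,g_i\,g_{j(i)}'\big(1+o(1)\big),\qquad
|g_i'|\leq|g_i|^2,\qquad g_{i-1}'=o(g_i'),
\end{equation}
with constants $c_i>0$. Assume this below $i$. By Lemma \ref{est}, $u_i$ is
a constant plus a sum of functions $R_j$, $j<i$, that are holomorphic and
$O(\rme^{-\varepsilon\re g_j})$ on $E_j(B)$. By the second estimate in
\eqref{deriv}, the disc of radius $|g_j|^{-3}$ about a point of $E_j(2B)$
lies in $E_j(B)$. After doubling $B$, Cauchy's estimate gives $u_i'=o(1)$.
The first formula follows. It implies the other two, since
$|g_{j(i)}|=O(\log^2|g_i|)$ and $|g_i/g_{i-1}|\to\infty$.

{\bf Step 2: A half-plane.}
Put $q=j(m)$ and
\[
\zeta=\log g_m-1/g_0.
\]
Then $\zeta'=c_mg_q'(1+o(1))$. Starting at a large real value $\zeta_0$, we
continue the inverse function along $\zeta_0+\rmi v$, $0\leq v\leq\pi/2$, as
long as it stays in $E_m(B)$. Limits refer to $\zeta_0\to\infty$ and are
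uniform in $v$.

For $j\leq q$ we have $\rmd g_j/\rmd\zeta=O(1)$. So $g_j$ stays within
$O(1)$ of its real starting value. By \eqref{deriv},
$\rmd g_j/\rmd\zeta=d_j(1+o(1))$, where $d_j>0$ is the starting value, and
$d_j\to0$ for $j<q$. Let $\eta$ be the starting value of $d_0/g_0^2$. Then
$\eta\to0$ and $d_j=O(\eta|g_j|^4)$. In particular $1/\eta=O(|g_q|^4)$.
Integration in $v$ gives
\begin{align*}
\arg g_m&=v\big(1-\eta(1+o(1))\big),\\
\arg g_i&=v\,c_i\,d_{j(i)}\big(1+o(1)\big),\\
\arg g_i-\arg g_{i-1}&=v\,c_i^*\,d_l\big(1+o(1)\big)\qquad(i\geq2),
\end{align*}
where $c_i^*>0$ and $g_l$ is the last variable in $a_i-a_{i-1}$. Thus
$0\leq\arg g_1\leq\ldots\leq\arg g_m$, and $\cos\arg g_i\geq c\eta$ for all
$i\geq1$ and some $c>0$.

If $j(i)<q$, then $\arg g_i\to0$. If $j(i)=q$, then $1/\eta=O(\log^4|g_i|)$.
In both cases $\re g_i\geq|g_i|^{2/3}$. Hence $|\im g_i|/(\re g_i)^2\to0$
and $\re g_0/\re g_1\to0$. For $i\geq2$,
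\[
\frac{\re g_{i-1}}{\re g_i}\leq
\Big|\frac{g_{i-1}}{g_i}\Big|\big(1+O(d_l/\eta)\big)
=O\big(\rme^{-\varepsilon|g_l|}|g_l|^4\big)\longrightarrow0.
\]
So \eqref{region} holds with $2B$ along the path, and the continuation
reaches $v=\pi/2$. The same is true for negative $v$.

Consequently $g_0$ is a holomorphic function of $z=\rme^{\zeta}$ on a right
half-plane, with values in $E_m(B)$. There $\re\ell_{k-1}=o(\re\ell_k)$, and
$z/\ell_k\to1$ on the real axis. By \eqref{flat} the function $G$ vanishes
on this half-plane. By analyticity it vanishes for all real
$g_0>\max(4C(p),\kappa_j)$. As $w$ and the $\kappa_j$ range over an open
set, the proof is complete.
\end{proof}

From now on we delete coefficients with zero series.

\begin{lem}\label{est}
A bounded term of level $k$ is the sum of a term of level $0$ and of terms
$R_j$ of level $j$, $1\leq j\leq k$, with
$R_j=O(\rme^{-\varepsilon\re\ell_j})$ on small real and complex domains. A
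small term is as small as we wish on sufficiently small domains.
\end{lem}

\begin{proof}
By (T2), $|G-G_0|\leq\exp(-2\varepsilon\re\ell_k+C'\re\ell_{k-1})$. The
constant $C'$ is bounded on compact sets of parameters, hence near $p_0$.
Take $C>C'/\varepsilon$ and repeat the argument with $G_0$. If $G$ is small,
the remaining term of level $0$ vanishes at $w=0$.
\end{proof}

\subsection{Calculus of terms}

\begin{lem}\label{calc}
\begin{enumerate}
\item The terms of level $k$ form an algebra. It is closed under
$\partial_j=\partial/\partial w_j$ if $h_j\geq k$.
\item Let $\varphi$ be a small term of level $h_j$ that involves only
variables of height at most $h_j$. Substituting $\varphi$ for $w_j$ in the
bound scales gives a frame, and the substitution maps terms to terms of this
frame.
\item Let $G$ be a small term of level $h_j$ that involves only
$w_1,\ldots,w_j$, and let $\partial_j\hat G$ have a non-zero constant term.
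Then there is a small term $\varphi$ of level $h_j$, involving only
$w_1,\ldots,w_{j-1}$, whose substitution for $w_j$ makes $G$ and $\hat G$
zero.
\end{enumerate}
These operations are compatible with the passage to series.
\end{lem}

\begin{proof}
The scales up to $\ell_{h_j}$ do not depend on $w_j$. With this, (1) is
immediate.

(2) Above level $h_j$ we simply substitute in the coefficients. Up to that
level we use induction on the common level $k$ of $G$ and $\varphi$. Write
$\varphi=\varphi_0+\psi$, where $\varphi_0$ is the coefficient of exponent
zero. Then $\psi$ and its $w$-derivatives are bounded by
$\exp(-\varepsilon\re\ell_k+C'\re\ell_{k-1})$. Taylor's formula gives the
expansion
\[
G(\varphi)\sim\sum_{\lambda,i}\frac1{i!}
(\partial_j^iG_{\lambda})(\varphi_0)\,\psi^i\,\rme^{-\lambda\ell_k}
\]
with remainders as in (T2). The only condition on the new domain is that
$\varphi$ and its successive coefficients of exponent zero take values in
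the old range of $w_j$. By Lemma \ref{est} these finitely many conditions
can be met, and this gives (T1). Each new $c_{\lambda\beta}$ is a polynomial
over $\mathbb Q$ in the old ones, and this gives (T3).

Using an auxiliary variable, we see that $\rme^{c\varphi}$ and, for
$c\neq0$, $1/(c+\varphi)$ are terms whenever $\varphi$ is small.

(3) On a small domain $\partial_jG$ is close to a non-zero constant for
$|w_j|<\delta$. Shrink the domain in the other variables until $G|_{w_j=0}$
is much smaller than $\delta$. The contraction principle gives a unique real
or complex solution $\varphi$, with the regularity in (T1). By induction on
the level, $G_0=0$ is solved by a small term $\varphi_0$. The expansion
above determines the further coefficients recursively, as polynomials in the
$(\partial_j^iG_{\lambda})(\varphi_0)$ and in
$1/(\partial_jG_0)(\varphi_0)$. So they are terms with a common domain and
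satisfy (T3).

Let $S$ be a long partial sum. Where $|S|<\delta$ we have
$\varphi-S=O(G(S))$, and $G(S)$ obeys the bound in (T2). Elsewhere
$\re\ell_k=O(\re\ell_{k-1})$, and that bound is trivial. Differentiating the
equation gives the bounds for the derivatives.
\end{proof}

\subsection{Monomialization}

Fix a free ultrafilter on $\N$. Limits and statements about sequences refer
to it. A {\bf point} of a frame is a sequence of values of the coordinates,
at $p=p_0$, with $w\to0$ and $\ell_k/\ell_{k-1}\to\infty$ for all $k$. It
lies in every real domain.

Let $z$ be a sequence of non-zero numbers. Subtract from $\log|z|$ a
multiple of a scale comparable to it, so that the difference has smaller
order, and repeat as long as possible. We obtain
\begin{equation}\label{logz}
\log|z|=-\lambda\cdot\ell+\varrho.
\end{equation}
If $\varrho$ is bounded, then $z=\mm^{\lambda}(c+o(1))$ with $c\neq0$.
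Otherwise $|\varrho|=O(|\log|z||)$ tends to infinity and is comparable to no
scale. We can then insert $|\varrho|$ as a new free scale at its place in
the order, and renumber levels and heights. Terms remain terms, and $\pm z$
becomes a monomial.

We use three {\bf modifications} of a frame with a point. Each maps terms to
terms with the same value at the point.
\begin{itemize}
\item {\bf Substitution.} Replace $w_j$ by $\varphi+\mm^{\lambda}w_j$,
provided the new $w_j$ tends to zero at the point. Here $\varphi$ is a small
term of level $h_j$ that involves only $w_1,\ldots,w_{j-1}$, and
$\mm^{\lambda}$ is a monomial of level $h_j$ with $\lambda\geq0$. This is
injective on series and preserves normality.
\item {\bf Raising.} Let $h=h_j<r$ and
$|w_j|\leq\rme^{-\varepsilon\ell_{h+1}}$ at the point. Then the height of
$w_j$ can be raised by one, and the variables reordered. If $\ell_{h+1}$ is
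free, nothing else changes. If it is bound, first substitute
$\mm^{2\alpha_{h+1}}w_j$ for $w_j$. Then
$\psi=\ell_{h+1}-\ell_{h+1}|_{w_j=0}$ is small. Take $\ell_{h+1}|_{w_j=0}$
as the new scale, and multiply the coefficient of
$\rme^{-\lambda\ell_{h+1}}$ in each expansion by $\rme^{-\lambda\psi}$.
\item {\bf Elimination.} Suppose that $w_j$ is zero at the point. Or suppose
that, for $z=w_j$, the monomial in \eqref{logz} has level $h_j$, that
$\varrho$ is unbounded, and that $\varrho=o(\ell_{h_j+1})$ if $h_j<r$. In
this case insert $|\varrho|$ and give $w_j$ the height $h_j+1$. Substitute
zero or the signed monomial for $w_j$, and drop this variable.
\end{itemize}

\begin{prop}\label{mono}
Given a frame with a point and finitely many terms, there are finitely many
modifications after which each of the terms is zero or normal.
\end{prop}

\begin{proof}
Among the frames that can be reached, choose one with minimal $n$, and among
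these one with minimal $\sum_j(r-h_j)$. Substitutions preserve this
property. Neither raising nor elimination is possible, so \eqref{logz} shows
that at the point
\begin{equation}\label{immed}
w_j=\mm^{\lambda}\big(c+o(1)\big),\qquad c\neq0,\quad\lambda>0,\quad
\mm^{\lambda}\text{ of level }h_j.
\end{equation}
It suffices to make one term $G$ with $\hat G\neq0$ normal by substitutions.

List the variables of height $0$, then $\ell_1$, then the variables of
height $1$, then $\ell_2$, and so on. We use induction on the initial
segment of this list to which $G$ belongs, and substitute only for variables
in the segment. If the segment is empty, $G$ is a constant. If it ends with
$\ell_k$, make the first non-zero coefficient $G_{\lambda}$ normal. Then $G$
is normal.

Let the segment end with $w=w_j$. The terms
$G^i=\partial_j^iG|_{w=0}/i!$ belong to a shorter segment. Up to a common
monomial, their series lie in the image of a Noetherian ring
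$\R[[X_1,\ldots,X_s,w_1,\ldots,w_{j-1}]]$ under $X_i\mapsto\mm^{\mu_i}$. So
all $\hat G^i$ are combinations of finitely many non-zero ones, with bounded
coefficients. Make these normal and divide $G$ by the largest of their
monomials. Now $G$ is bounded, and some $\hat G^i$ has a non-zero constant
term. Call the least such $i$ the order $o$ of $G$. We use a second
induction on $o$. If $o=0$, then $G$ is normal.

Let $o\geq1$. Apply Lemma \ref{calc}(3) to $\partial_j^{o-1}G$ and
substitute $\varphi+w$ for $w$. Then $G^{o-1}=0$. Make the non-zero $G^i$
with $i<o$ normal. These steps do not change the order. With
$\mm=\mm^{\lambda}$ and $c$ as in \eqref{immed}, substitute $\mm(c+w)$ for
$w$. Divide by the largest monomial of the normal terms $G^i\mm^i$,
$i\leq o$. The result is bounded. Modulo positive monomials and the earlier
variables it equals $P(c+w)$, where $P\neq0$ is a polynomial of degree at
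most $o$ without a term of degree $o-1$. As $c\neq0$, it is not a root of
multiplicity $o$. So the order has dropped.
\end{proof}

\subsection{Proof of Theorem \ref{omin}}

We use the following theorem of Lion \cite{lion}, which rests on Wilkie's
theorem of the complement \cite{wilk}.

{\it For each $n$ let $\mathfrak F_n$ be an algebra of smooth functions on
$\R^n$ that contains the affine functions. Let the family be closed under
partial derivatives, composition with affine maps, and inversion of
functions without zeros. If every map $\R^n\to\R^n$ with components in
$\mathfrak F_n$ has only finitely many non-degenerate zeros, then the family
generates an o-minimal structure.}

Consider polynomials in $y\in\R^n$ and in functions $F(p_0,\xi(y))$. Here
$F$ is one of the given functions, and $\xi$ is a rational map with nowhere
vanishing denominators from $\R^n$ to some $K\times[T_1,\infty)^m$. Let
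$\mathfrak F_n$ consist of the quotients of such polynomials whose
denominators have no zeros. The closure properties hold, and there are
surjective maps $\xi$. So it suffices to exclude a sequence $y$ of distinct
non-degenerate zeros of a map $f$ with components in $\mathfrak F_n$.

{\bf Step 1: A frame.}
Consider the sequences $(x,T)=\xi(y)$ for all $F$ and $\xi$ that occur in
$f$. Lengths with a finite limit are counted among the $x$. Write the vector
of all remaining lengths as $\sum_k\lambda^{(k)}M_k+O(1)$, where
$\lambda^{(k)}$ are constant vectors and $1\ll M_1\ll M_2\ll\ldots$. For
this, split off the component in the limit direction and repeat.

Start with the empty frame and treat $M_1,M_2,\ldots$ in turn. By
\eqref{logz}, $M_k$ is the value of a normal term after we add a variable of
height $0$ or a free scale. It dominates all scales present, and we append
the term as a bound scale. Next, represent the entries of $y$ by terms in
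the same way. With further variables of height $0$ we can write
\[
x_i=a_i+w_{(i)},\qquad T_i=\lambda_i\cdot\ell+c_i+w'_{(i)},
\]
where $\lambda_i>0$ involves only bound scales. So these are terms, and so
is $\rme^{-T_i}$.

{\bf Step 2: Each $F(p,x,T)$ is a term.}
Use induction on the largest index $k$ of a scale that occurs in the
$\lambda_i$ belonging to $F$. Expand $F$ by Lemma \ref{coeff} in all $T_i$
that contain $\ell_k$. These $T_i$ are terms of level $k-1$, and
$\re T_i\geq\varepsilon\re\ell_k$. The coefficients are admissible functions
of the other lengths, and hence terms of level $k-1$. Collecting equal
powers of $\rme^{-\ell_k}$ gives (T2). For large $C(p)$ the complex domain
is mapped into the set in (A2), so Lemma \ref{coeff} gives (T1). The series
is a power series in $w$ and in the finitely many small series
$T_i^j\rme^{-T_i}$, $0\leq j\leq4$. So its exponents lie in a grid, and
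Lemma \ref{lift} gives the rest of (T3).

{\bf Step 3: Conclusion.}
The numerators of $\xi(y)-(x,T)$, of $f$ and of the Jacobian determinant of
$f$ are polynomials in $y$, $x$, $T$ and in functions $F(p_0,x,T)$. Thus
they are the values of terms. By Proposition \ref{mono} we may assume that
each is zero or normal. A normal term has no zeros on a small domain. Hence
the terms of the first two kinds, which vanish at the point, vanish
identically, and the last one vanishes nowhere.

So the term $y$ maps the fibre of a small domain $D_r(U,C)$ over $p_0$
continuously into the discrete set of non-degenerate zeros of $f$. By Lemma
\ref{conn} it is constant on the fibre of $D_r(U,4C)$. This fibre contains
infinitely many members of our sequence, which is a contradiction.
\hfill Q.E.D.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The moduli space\label{moduli}}

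\subsection{Graphs}

Let $u_*$ be a stable $J_{p_*,s_*}$-holomorphic map. Add auxiliary marked
points until its domain is stable and the hypothesis of Proposition
\ref{local} holds. Let $\CC\to B$ be a plumbing family that is a universal
deformation. Gromov convergence to $u_*$ means that the domains can be
identified with fibres $\CC_b$, $b\to0$, so that the maps become arbitrarily
close to $u_*$. Thus $Z$ covers a neighbourhood of $(p_*,s_*,u_*)$ in the
space of all triples $(p,s,u)$. If $Z$ is small, its maps are stable and
have the type and class of $u_*$.

The doubles of the fibres belong to a proper holomorphic family of stable
curves, which embeds pluricanonically in a projective space. After shrinking
$B$, this makes $\CC$ a compact subanalytic set.

We also need the values of $u$ at all points. The pairs $(\CC_b,z)$ with
$z\in\CC_b$ and $b$ near $0$ are covered by finitely many plumbing families
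in which $z$ is one more interior marked point. This holds because
forgetting a marked point is a proper map. Their central fibres arise from
$\Sigma_*$ by inserting spheres or discs, and their bases map
subanalytically to $\CC$. Extend $u_*$ to the new components by constants.
The kernel of the linearized operator is unchanged, so Proposition
\ref{local} applies again and gives sets $Z'$. A holomorphic sphere or disc
with small image is constant. By parts (1) and (2) of that proposition,
after shrinking $U$ and $O$, the value $u(z)$ is the last entry of a point
of some $Z'$ over $(p,s,b,y,z)$, and of every such point.

Take $O$ to be a compact box. We conclude that there are finitely many
admissible functions in terms of which, for each $p\in U$, the compact set
$Z_p$ and the graph
\[
\Gamma_p=\big\{\big(s,b,y,z,u(z)\big)\;\big|\;(s,b,y)\in Z_p,\ z\in\CC_b\big\}
\]
are definable. We include among them $\rme^{-T}$ and the restricted analytic
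functions that describe the families and the twist angles.

\subsection{Proof of the Theorem}

The space of triples $(p,s,u)$ is second countable. So countably many of the
above neighbourhoods cover it, for all $\mathbf g$ and $A$. Apply Theorem
\ref{omin} to the resulting functions, and fix $p$ in the comeagre set.

By compactness, finitely many of the sets $Z_p$, restricted to
$s\in[0,1]^d$, cover $\Mbar$. Their disjoint union $X$ is compact and
definable, and $X\to\Mbar$ is a continuous surjection. Two points are
identified if they have the same $s$ and there is an isomorphism $\phi$ of
their domains, respecting the original markings, with $u'\circ\phi=u$. This
equivalence relation is closed because $\Mbar$ is Hausdorff.

It is also definable. Indeed, $\phi$ extends to the doubles, and its graph
is then an algebraic curve of bounded degree in a product of two projective
spaces. Such curves lie in one semialgebraic family. Conversely, a
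homeomorphism between the domains whose graph is cut out by such a curve is
holomorphic. Since $\CC$ and $\Gamma_p$ are definable, the existence of
$\phi$ is expressed by a first-order formula.

The quotient of a compact definable set by a closed definable equivalence
relation is a compact definable set, with a definable quotient map
\cite[Chapter 10]{dries}. Thus $\Mbar$, its projection to $[0,1]^d$ and its
evaluation maps are definable. The topological type of the domain is read
off from the equations $t_i=0$. Derivatives of definable functions are
definable. So $\Gamma_p$ shows that jet relations and the existence of an
injective point are definable conditions. By the preceding paragraph, so is
the condition that the domain is biholomorphic to a given surface.

A compact definable set has a finite triangulation that respects finitely
many given definable subsets \cite[Chapter 8]{dries}. A continuous definable
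map is trivial over the cells of a finite partition of its target, again
respecting such subsets \cite[Chapter 9]{dries}. This proves the Theorem.
\hfill Q.E.D.

\subsection{Enumerative consequences\label{conseq}}

For a jet relation $R$, let $\MM_R\subset\Mbar_{\mathbf g}(A,J)$ be the
space of somewhere injective curves with smooth domain that satisfy $R$. The
conformal structure of the domain may be free, or fixed as in
\cite[Section 4.4]{zehm}. Transversality theorems such as those in
\cite{mcsa,zehm} make these spaces manifolds for a comeagre set of $J$,
which can be intersected with ours.

\begin{cor}
For generic $J$ and all $\mathbf g$, $A$ and $R$, the space $\MM_R$ has the
homotopy type of a finite complex. If it is discrete, then it is finite. If
it has dimension $k\geq 0$, its Gromov limits outside $\MM_R$ form a set of
dimension less than $k$, and each of them is the endpoint of a path in
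$\MM_R$.
\end{cor}

\begin{proof}
The space $\MM_R$ is a finite union of open simplices. Its other limit
points lie in proper faces of these simplices.
\end{proof}

\begin{cor}
For a generic path $(J_s)$ and given $\mathbf g$, $A$ and $R$, there are
finitely many points of $[0,1]$ such that the pair
$\big(\Mbar_{\mathbf g}(A,J_s),\MM_R\big)$ is topologically trivial over
each complementary interval.
\end{cor}

\begin{proof}
This is the case $d=1$ of the Theorem.
\end{proof}

\begin{cor}
For a generic family and given $\mathbf g$, $A$ and $R$, consider the curves
in $\MM_R$ whose marked points are mapped to prescribed points. The number
of components of this space, and hence the number of isolated curves in it,
is bounded independently of $s\in[0,1]^d$ and of the prescribed points.
\end{cor}

\begin{proof}
Apply the triviality theorem to the definable map $(s,\ev)$.
\end{proof}

\begin{rem}
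Countably many restricted analytic functions may be added in advance to the
family in Theorem \ref{omin}. So the corollaries also hold for incidence
conditions with a given countable collection of analytic maps from closed
manifolds to $M$ or $L$. Such maps span the rational homology.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
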